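\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand\ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Int{\operatorname{int}}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\CP{\mathbb{CP}}
\newcommand\HP{\mathbb{HP}}
\newcommand\spin{\mathrm{Spin}}
\newcommand\spinc{\mathrm{Spin}^c}
\numberwithin{equation}{section}

\begin{document}
\title[Surgery and constant positive $Q$-curvature]{Surgery and the classification of simply connected manifolds with positive scalar and constant positive $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed simply connected manifold of large dimension has a metric with positive scalar curvature and constant positive $Q$-curvature as soon as it has a metric with positive scalar curvature. The same holds in every dimension $n\geq5$ if the second homology group is torsion-free. We also prove that simultaneous positivity of the two curvatures is preserved by surgeries of codimension at least four. In particular, for every $n\geq5$ such metrics occur with any finitely presented fundamental group.
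\end{abstract}
\maketitle

\section{Introduction}\label{intro}
The existence problem for constant positive scalar curvature has an analytic half and a topological half. The solution of the Yamabe problem (see \cite{LP}) reduces it to finding a metric with $R_g>0$. Gromov and Lawson \cite{GL} and Schoen and Yau \cite{SY} proved that this condition survives surgeries of codimension at least three. On this basis, Gromov and Lawson \cite{GL} and Stolz \cite{St92} showed that a closed simply connected manifold of dimension $n\geq5$ has such a metric unless it is spin and its Dirac index $\alpha(M)\in KO_n$ is nonzero.

The fourth-order counterparts of the conformal Laplacian and the scalar curvature are the Paneitz operator $P_g$ \cite{Pa} and Branson's $Q$-curvature \cite{Br}. For $n\geq5$, the metric $\psi^{\frac4{n-4}}g$ has constant $Q$-curvature $Q_0$ exactly when
\begin{equation}
P_g\psi=\frac{n-4}2\,Q_0\,\psi^{\frac{n+4}{n-4}},\qquad \psi>0 .
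\end{equation}
Qing and Raske \cite{QR} solved this equation on a class of locally conformally flat manifolds. Lin \cite{Lin} obtained solutions on connected sums of dimension $n\geq6$, when one summand carries a nondegenerate solution and the other has a positive Paneitz Green's function. Gursky and Malchiodi \cite{GM} then solved it whenever $R_g>0$ and $Q_g>0$; see also Hang and Yang \cite{HY}. By Gursky, Hang and Lin \cite{GHL} for $n\geq6$, and by Li \cite{Li} for $n=5$, a conformal class contains a metric with $R>0$ and $Q>0$ if and only if its Yamabe invariant and its Paneitz operator are positive.

These results settle the analytic half of the problem in the positive case. They do not say which manifolds carry such a conformal class. The surgery theorems for pointwise conditions on the curvature tensor, such as Hoelzel's \cite{Ho}, do not apply, since $Q_g$ contains $\Delta_gR_g$. Moreover $Q_g$ contains a negative multiple of $|\ric_g|^2$, which is very large on a thin neck. Our main result is that, for simply connected manifolds of large dimension, there is nevertheless no new obstruction.

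\begin{theorem}\label{Thm1}
There is an integer $n_0$ with the following property. Let $M$ be a closed simply connected manifold of dimension $n\geq5$. Assume that $n\geq n_0$ or that $H_2(M;\Z)$ is torsion-free. Then the following are equivalent.\\
(i) $M$ has a metric with positive scalar curvature and constant positive $Q$-curvature.\\
(ii) $M$ has a metric with positive scalar curvature.\\
(iii) $M$ is not spin, or $M$ is spin and $\alpha(M)=0$.
\end{theorem}

We call a metric \emph{positive} if $R_g>0$ and $Q_g>0$. A closed manifold, possibly disconnected or empty, is \emph{positive} if it has such a metric. By \cite{GM} this is equivalent to (i). Theorem \ref{Thm1} rests on two gluing results. The first includes connected sums and all surgeries of codimension at least four, and needs no nondegeneracy condition.

\begin{theorem}\label{Thm2}
Let $g$ be a positive metric on a closed manifold $M$ of dimension $n\geq5$. Let $K\subset M$ be a closed submanifold of codimension $m+1\geq4$ with trivialized normal bundle, and let $V$ be a compact manifold with $\partial V=K$. Then
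\[
\widetilde M=\big(M\setminus(K\times \Int D^{m+1})\big)\cup(V\times S^m)
\]
has a positive metric which equals $g$ outside any prescribed neighborhood of $K$.
\end{theorem}

The proof of Theorem \ref{Thm2} fails in codimension three. The second result replaces it there. It encloses a singular cycle of codimension three in a domain with positive boundary.

\begin{theorem}\label{Thm3}
There is an integer $n_0\geq16$ such that the following holds for $n\geq n_0$. Let $W$ be a compact $(n+1)$-manifold with nonempty boundary, $H$ an abelian group, and $o\in H^3(W,\partial W;H)$. Then there is a compact smooth domain $V\subset\Int W$ such that $\partial V$ is positive and $o$ restricts to zero in $H^3(W\setminus\Int V,\partial W;H)$.
\end{theorem}

\begin{cor}\label{Cor1}
Let $n\geq5$. A closed $2$-connected $n$-manifold, for example a homotopy sphere, satisfies (i) if and only if its $\alpha$-invariant vanishes. Every finitely presented group is the fundamental group of a closed $n$-manifold satisfying (i).
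\end{cor}

\noindent\textbf{Remark 1.}
Connected sums were treated in \cite{Lin}, and for the Paneitz analogue of the Yamabe invariant by Raske \cite{Ra}. The closest topological results we know are those of Botvinnik and Labbi \cite{BL} on the second-order condition $R_g>0$, $\sigma_2(A_g)>0$, where $A_g$ is the Schouten tensor. They obtain surgeries of codimension at least five, applications to $3$-connected manifolds, and arbitrary fundamental groups for $n\geq6$.\\

\noindent\textbf{Remark 2.}
We have not computed $n_0$, and our proof gives a very large value. We do not decide the case in which $5\leq n<n_0$ and $H_2(M;\Z)$ has torsion.\\

Section \ref{pre} collects the facts we need about $Q$-curvature, and Section \ref{four} proves Theorem \ref{Thm2}. Theorem \ref{Thm3} takes three steps. We build a model hypersurface with estimates independent of the dimension in Section \ref{model}, transplant it to $W$ in Section \ref{app}, and show that its Paneitz operator is positive in Section \ref{pan}. Section \ref{main} contains the bordism arguments which give Theorem \ref{Thm1}.

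\section{Gluing Construction}\label{gluing}

\subsection{Background material}\label{pre}
Let $n\geq5$, $J=\frac R{2(n-1)}$ and $A=\frac1{n-2}(\ric-Jg)$. Then
\begin{align}
Q&=-\Delta J-2|A|^2+\frac n2J^2=-\frac{\Delta R}{2(n-1)}+c_nR^2-\frac{2|\ric|^2}{(n-2)^2},\label{Q}\\
P\varphi&=\Delta^2\varphi+\operatorname{div}\big((4A-(n-2)Jg)\,d\varphi\big)+\frac{n-4}2Q\varphi,
\end{align}
where $c_n=\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}$. Put $D=-\Delta+\frac{n-4}{4(n-1)}R$. On a closed manifold, integration by parts gives
\begin{align}\label{square}
\int\varphi P\varphi&=\int(D\varphi)^2+(2Jg-4A)(\nabla\varphi,\nabla\varphi)+(n-4)(J^2-|A|^2)\varphi^2\\
&=\int(D\varphi)^2+\frac1{n-2}\int\Big(\frac{nR}{n-1}g-4\ric\Big)(\nabla\varphi,\nabla\varphi)\notag\\
&\qquad+\frac{n-4}{(n-2)^2}\int\Big(\frac{nR^2}{4(n-1)}-|\ric|^2\Big)\varphi^2 .\notag
\end{align}
We use two analytic theorems on closed manifolds.
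\begin{itemize}
\item[(A1)] If $n\geq5$, a positive metric is conformal to one with $R>0$ and constant $Q>0$ \cite[Theorem D]{GM}.
\item[(A2)] If $n\geq6$ and both the conformal Laplacian and $P_g$ are positive definite, then $g$ is conformal to a positive metric \cite{GHL}.
\end{itemize}

When $|\ric|^2=R^2/m$, the last two terms of \eqref{Q} add up to $q_{n,m}R^2$, where $q_{n,m}=c_n-\frac2{m(n-2)^2}$. This increases with $m$, and
\begin{equation}
q_{n,3}=\frac{(n-4)^2(3n-4)}{24(n-1)^2(n-2)^2},\qquad q_{n,2}=\frac{n^2-10n+12}{8(n-1)^2(n-2)} .
\end{equation}
So $q_{n,m}>0$ if $m\geq3$, or if $m=2$ and $n\geq9$.

\begin{lemma}\label{bundle}
Let $F^m$ be a closed Einstein manifold with $R>0$. Let $M^n$ be closed and a fiber bundle with fiber $F$ whose structure group acts by isometries. If $m\geq3$, or if $m=2$ and $n\geq9$, then $M$ is positive.
\end{lemma}
\begin{proof}
Take a connection metric and multiply the metric of the base by a constant tending to infinity. Near every point the metrics converge smoothly to $F\times\R^{n-m}$, uniformly in the point. The limit has $R>0$ and $Q=q_{n,m}R^2>0$.
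\end{proof}
The base may be a point. Thus the lemma covers products of Einstein manifolds with $R>0$, which are Einstein after scaling the factors.

\subsection{Surgery in codimension at least four}\label{four}
We create a small cone angle along $K$ and then narrow the cone slowly. The cones that appear are conformal to the model spaces used by Ammann, Dahl and Humbert \cite{ADH} for the Yamabe invariant.

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $g_0$ be the round metric of $S^m$ and $k=\dim K$. For a function $\kappa(r)$, put
\[
\bar g_\kappa=g_{\R^k}+dr^2+\frac{r^2}{1+\kappa}\,g_0 .
\]
If $\kappa$ is constant, then $|\ric|^2=R^2/m$ and $\Delta r^{-2}=-2(m-3)r^{-4}$, so
\begin{equation}\label{cone}
R=\frac{m(m-1)\kappa}{r^2},\qquad Q=\frac{(m-3)R}{(n-1)r^2}+q_{n,m}R^2 .
\end{equation}
Both are positive for $\kappa>0$, because $m\geq3$.

\emph{Step 1: creating the cone.} Take $\kappa=t(1+\sqrt r)$, with $t>0$ small and $r\leq1$. By scaling, $r^2R_{\bar g_\kappa}$ and $r^4Q_{\bar g_\kappa}$ are smooth functions of $(t,\tau)$, where $\tau=t\sqrt r$. They are nonnegative at $\tau=0$ by \eqref{cone}. The scalar curvature of $dr^2+f^2g_0$ is $-2mf''/f+m(m-1)(1-f'^2)/f^2$. From this and \eqref{Q}, their $\tau$-derivatives at $(0,0)$ are
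\[
\tfrac32m\big(m-\tfrac12\big)\qquad\text{and}\qquad \tfrac32m\big(m-\tfrac12\big)\cdot\frac{\frac32(m-\frac52)}{2(n-1)} .
\]
Both are positive. So for some $b>0$ and all small $t$, both functions are at least $bt\sqrt r$.

Identify a neighborhood of $K$ with $K\times D^{m+1}$ by the normal exponential map, let $r$ be the distance to $K$, and set
\[
g_\kappa=g-\frac\kappa{1+\kappa}\,r^2g_0 .
\]
At a point at distance $r$ from $K$, use normal coordinates on $K$ and rescale lengths by $r^{-1}$. Then the $4$-jet of $g$ is Euclidean up to $O(r)$, and the $4$-jet of $g_\kappa-g=\bar g_\kappa-\bar g_0$ is $O(t)$. Since $R$ and $Q$ are smooth functions of the $4$-jet which vanish at the Euclidean one,
\begin{align*}
r^2R_{g_\kappa}&=r^2R_g+r^2R_{\bar g_\kappa}+O(tr),\\
r^4Q_{g_\kappa}&=r^4Q_g+r^4Q_{\bar g_\kappa}+O(tr).
\end{align*}
Hence $g_\kappa$ is positive on $0<r\leq r_0$, where $r_0$ is independent of $t$ and as small as we like. Cut $\kappa$ off to zero on $r_0\leq r\leq2r_0$, and fix $t$ so small that the metric stays positive there.

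\emph{Step 2: narrowing the cone.} Fix a smooth function $F>0$ with $F=1$ on $[0,1]$ and $F(r)=r$ for $r\geq2$. Rescale
\begin{equation}\label{bend}
g_{\R^k}+dr^2+\epsilon^2F(r)^2g_0
\end{equation}
at a point with $r\leq3$ so that the sphere has radius one. As $\epsilon\to0$ it converges smoothly to $\R^{n-m}\times S^m$, uniformly in the point. Fix $\epsilon$ with $\epsilon^2(1+t)<1$ such that \eqref{bend} is positive for $r\leq3$.

The interval $[t,\epsilon^{-2}-1]$ is compact. So by \eqref{cone}, a metric is positive wherever its rescaled $4$-jet is within a fixed small distance of that of some $\bar g_\kappa$ with constant $\kappa$ in this interval. This allows two changes very close to $K$. First, the rescaled jets of the metric from Step 1 tend to those of $\bar g_t$ as $r\to0$. So we can pass by a cutoff on some annulus $r_1\leq r\leq2r_1$ to the metric $g_K+dr^2+\frac{r^2}{1+t}g_0$. Second, further inside we replace $t$ by a slowly varying function of $\log r$ which ends at the value $\epsilon^{-2}-1$. The metric is still positive, and near $K$ it is $g_K+dr^2+\epsilon^2r^2g_0$.

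\emph{Step 3: attaching $V\times S^m$.} For small $r_2$, use on $r\leq3r_2$ the metric
\[
g_K+dr^2+\epsilon^2r_2^2F(r/r_2)^2g_0 .
\]
After rescaling, it converges to \eqref{bend} as $r_2\to0$, so it is positive. It is a product for $r\leq r_2$. Fix a metric $g_V$ on $V$ which is the product of $g_K$ with an interval near the boundary, and attach $(V\times S^m,\,g_V+\epsilon^2r_2^2g_0)$ at $r=0$. For small $r_2$ this piece is positive as well, as in Lemma \ref{bundle}.
\end{proof}

\subsection{A model hypersurface in codimension three}\label{model}
For $m=2$ and small $\kappa$, the $Q$-curvature in \eqref{cone} is negative. We use \eqref{square} instead, in which the last two terms carry a factor of order $1/n$. The difficulty is that a cycle of codimension three may have singular strata of all codimensions up to $n+1$, while our estimates must not depend on $n$. We first treat a model cycle.

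For $x\in\R^N$, let $x_{(0)}\geq x_{(1)}\geq\dots\geq x_{(N-1)}$ be its ordered coordinates. Define
\begin{equation}
d_j=x_{(0)}-x_{(j)},\qquad \Sigma_j=\{d_j=0\},\qquad \Lambda_j=\Big(1+\sum_{m=j}^{N-1}d_m^{-4}\Big)^{1/4},
\end{equation}
with $\Lambda_j=1$ for $j\geq N$. The functions $d_j$ are $2$-Lipschitz, and $\Sigma_j$ has codimension $j$. We fix
\[
c=10^5,\qquad \eta=\tfrac1{200},\qquad \Lambda=\Lambda_c .
\]
For $I\subset\{1,\dots,N\}$, let $E_I$ be the space of vectors supported in $I$ with coordinate sum zero, and let $\pi_I$ be the orthogonal projection onto it.

For a symmetric endomorphism $S=S_+-S_-$, write $\|S\|$ for the operator norm and $|S|_1=\tr S_++\tr S_-$ for the trace norm. For $0\leq\mu\leq\frac18$ put
\begin{equation}
p(S)=\tr S_+-10\tr S_--\tfrac32\|S\|,\qquad p_\mu(S)=p(S)-\mu|S|_1 .
\end{equation}
The function $p_\mu$ is concave and positively homogeneous, hence superadditive. It satisfies $|p_\mu(S)|\leq12|S|_1$, and $p_\mu(\Pi)\geq\frac14$ for every orthogonal projection $\Pi$ of rank at least two. Second fundamental forms of boundaries are taken positive on balls, and are extended by zero on the outward unit normal $\nu$.

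\begin{prop}\label{p1}
There is an absolute constant $C_0$ such that, for every $N\geq4$, there is a closed domain $U\subset\R^N$ with smooth boundary $X$ and the following properties.\\
(1) $U$ is invariant under permutations of the coordinates and under translation along $(1,\dots,1)$. Also $\Sigma_3\subset\Int U$ and $U\subset\{d_3\leq1\}$.\\
(2) $\Lambda$ is bounded on $X$, and there is $\ell$ such that $\nu_i(x)=0$ whenever $x_i<x_{(0)}-\ell$. These two bounds may depend on $N$.\\
(3) The second fundamental form of $X$ satisfies $\|S\|\leq C_0\Lambda$ and $p(S)\geq1-\eta\Lambda$.
\end{prop}

We attach tubes around the cells of $\Sigma_{N-1},\dots,\Sigma_3$ in turn. The bending curve is that of Gromov and Lawson \cite{GL}; it was used for boundaries of handlebodies by Carr \cite{Ca}, and see also Sha \cite{Sh}. The point here is the uniformity in $N$. We obtain it by making the radius of each tube proportional to a smoothed distance to the boundary of its cell.

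\begin{proof}
Let $\mu_j=\frac18-2^{-j}$, and let $e_3,e_4,\dots$ be positive numbers to be chosen at the end. Starting from $U_N=\emptyset$, we construct $U_{N-1}\subset\dots\subset U_3$ with smooth boundaries $X_j$. Each $U_j$ will have the symmetries in (1), the property of $\nu$ in (2), and the following properties.
\begin{itemize}
\item[(a)] $\Sigma_j\subset\Int U_j$, $U_j\subset\{d_j\leq1\}$, and $\Lambda_j\leq K_j\Lambda_{j+1}$ outside $\Int U_j$.
\item[(b)] For $x\in X_j$, the two open balls of radius $a\,d_j(x)$ tangent to $X_j$ at $x$ do not meet $X_j$.
\item[(c)] $p_{\mu_j}(S)\geq1+\mu_j-(1-\mu_j)\sum_{l=j}^{N-1}e_l\Lambda_{l+1}$ on $X_j$.
\end{itemize}
Here $a$ is an absolute constant, fixed in Step 4, and $K_j\geq1$ depends only on $j$ and $e_j$. Below, $C$ and the constants in $O(\cdot)$ are absolute, and $\delta>0$ is small depending only on $j$ and $e_j$. Suppose that $U_{j+1}$ has been constructed.

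\emph{Step 1: coordinates near a cell.} Let $|I|=j+1$. Put $r=|\pi_Ix|$, and for $i\notin I$ put $\gamma_i=\frac1{j+1}\sum_{l\in I}x_l-x_i$. Fix a nonincreasing cutoff $\chi$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On the convex set where all $\gamma_i>0$, define
\[
s=\Big(1+\sum_{i\notin I}\chi(\gamma_i/N)\,\gamma_i^{-4}\Big)^{-1/4},\qquad Z_I(t)=\{r\leq ts\}.
\]
The function $s$ is constant in the directions of $E_I$. We have $s\leq1$, $s\leq\gamma_i$ and $1+\sum\gamma_i^{-4}\leq2s^{-4}$. Differentiating term by term gives $|\nabla s^{-4}|\leq Cs^{-5}$ and $|\nabla^2s^{-4}|_1\leq Cs^{-6}$, so
\begin{equation}\label{ds}
|\nabla s|\leq C,\qquad|\nabla^2s|_1\leq C/s .
\end{equation}
On $Z_I(\frac1{10})$, the set $I$ indexes the $j+1$ largest coordinates, so these sets are disjoint for different $I$. There we also have $\gamma_i\leq x_{(0)}-x_i\leq\gamma_i+r$, and hence
\begin{equation}\label{compare}
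d_j\leq2r,\qquad d_{j+1}\geq s,\qquad\tfrac12\leq s\Lambda_{j+1}\leq2 .
\end{equation}

Let $u$ be the signed distance to $X_{j+1}$, negative inside $U_{j+1}$. (For $j=N-1$ we set $u=+\infty$, and statements about $d_{j+1}$ or $X_{j+1}$ are void.) Suppose $x\in Z_I(10\delta)$ and $|u|\leq40\delta s$. Let $x'$ be a nearest point of $X_{j+1}$, and let $S'$ be the second fundamental form there. Since $d_{j+1}(x')\geq s/2$, property (b) shows that $u$ is smooth near $x$, with $\nabla^2u=S'(1+uS')^{-1}$. Thus
\begin{equation}\label{du}
\|\nabla^2u\|\leq\frac4{as},\qquad|\nabla^2u-S'|_1\leq C\delta|S'|_1 .
\end{equation}
As $u$ is invariant under permutations of $I$, we have $\pi_I\nabla u=0$ where $r=0$. Integrating \eqref{du} from $x-\pi_Ix$ to $x$ gives
\begin{equation}\label{orth}
|\pi_I\nabla u|\leq C\delta\qquad\text{on }Z_I(10\delta)\cap\{|u|\leq30\delta s\}.
\end{equation}

\emph{Step 2: the bending curve.} There are $\epsilon=\epsilon(\delta)\in(0,\delta)$ and a closed convex set $\Gamma\subset\{z_1\geq0,\ z_2\geq\epsilon\}\subset\R^2$ with the following properties. It agrees with this quadrant outside $[0,\delta)^2$. Its boundary is smooth, with inner normal $(\cos\theta,\sin\theta)$ and curvature
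\begin{equation}\label{curv}
0\leq k\leq\delta+\frac{\sin\theta}{100z_2}.
\end{equation}
Indeed, $k=-d(\sin\theta)/dz_2$, and we take $\sin\theta=(\epsilon/z_2)^{1/200}\chi(4z_2/\delta)$ for $z_2\geq\epsilon$. The contribution of $\chi'$ to $k$ and the width $\int\tan\theta\,dz_2$ both tend to zero with $\epsilon$. We join the line $z_2=\epsilon$ smoothly by letting $k$ decrease to zero on a short arc, which changes $\epsilon$ slightly.

By convexity and \eqref{curv}, the two open discs of radius $z_2/4$ tangent at $z\in\partial\Gamma$ miss $\partial\Gamma$. Let $G$ be the signed distance to $\partial\Gamma$, positive in $\Gamma$. It follows that $G$ is smooth on the disc of radius $z_2/10$ about $z$, with $\|\nabla^2G\|\leq C/z_2$ there.

\emph{Step 3: definition of $U_j$, and property (a).} On $Z_I(\frac1{10})$ put $z=(u/s,r/s)$. Define
\[
U_j=U_{j+1}\cup\bigcup_{|I|=j+1}\{x\in Z_I(\delta):z(x)\notin\Int\Gamma\}.
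\]
Limit points of $Z_I(\delta)$ which are not in $Z_I(\delta)$ lie in $\Sigma_{j+1}\subset\Int U_{j+1}$. So $U_j$ is closed, and $X_j$ agrees with $X_{j+1}$ outside the sets $Z_I(\delta)$. The set $U_j$ has the required symmetries, and it contains every $Z_I(\epsilon)$. The two inclusions in (a) follow.

Suppose that $x\notin\Int U_j$ and $d_j\Lambda_{j+1}\leq\epsilon/(3\sqrt{j+1})$. Let $I$ index the $j+1$ largest coordinates. Then $\gamma_i\geq\frac12(x_{(0)}-x_i)$, so $s\geq1/(2\Lambda_{j+1})$. Hence $r\leq\sqrt{j+1}\,d_j<\epsilon s$, a contradiction. Since $\Lambda_j^4=\Lambda_{j+1}^4+d_j^{-4}$, (a) holds with $K_j=1+3\sqrt{j+1}/\epsilon$.

\emph{Step 4: smoothness and property (b).} In $Z_I(10\delta)$ we have $U_j=\{\Phi\leq0\}$, where $\Phi=sG(z)$. Let $x\in X_j\cap Z_I(5\delta)$, and let $B$ be the ball of radius $r(x)/40$ about $x$. If $z_1(x)>20\delta$, then $\Phi=r-\epsilon s$ on $B$, and the terms involving $u$ below are absent. Otherwise $z(B)$ lies within distance $z_2(x)/10$ of $z(x)$, and \eqref{du} and \eqref{orth} hold on $B$. In both cases $\Phi$ is smooth on $B$, and
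\begin{align}
\nabla\Phi&=G_1\nabla u+G_2\nabla r-\zeta\nabla s,\label{grad}\\
\nabla^2\Phi&=G_1\nabla^2u+\frac{G_2}r\,\Pi-\zeta\nabla^2s+\frac1s\sum_{i,l}G_{il}\,\xi_i\otimes\xi_l .\label{hess}
\end{align}
Here $\zeta=z\cdot\nabla G-G=O(\delta)$, $\xi_1=\nabla u-z_1\nabla s$ and $\xi_2=\nabla r-z_2\nabla s$. The map $\Pi$ is the projection onto the orthogonal complement of $\nabla r$ in $E_I$, and has rank $j-1\geq2$.

By \eqref{orth}, $|\nabla\Phi|=1+O(\delta)$, so $X_j$ is smooth. Formula \eqref{grad} gives the property of $\nu$ in (2), with a larger $\ell$. Indeed $\nabla u(x)$ is the normal at $x'$, while $\nabla r$ and $\nabla s$ involve only $I$ and the indices with $\gamma_i\leq2N$.

By \eqref{hess}, $\|\nabla^2\Phi\|\leq C_1/r(x)$ on $B$. The constant $C_1$ does not depend on $a$, because $4/(as)\leq1/r$ once $\delta$ is small compared with $a$. We fix $a=\min\{\frac1{160},\frac1{8C_1}\}$. Taylor's formula shows that $\Phi\neq0$ on the open tangent balls of radius $2ar(x)$ at $x$. Since $d_j\leq2r$, this proves (b) at $x$.

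Now let $x\in X_j$ lie in no $Z_I(5\delta)$. Then $x\in X_{j+1}$, and its tangent balls of radius $a\,d_j(x)\leq a\,d_{j+1}(x)$ miss $X_{j+1}$. Suppose that one of them contains a point $y\in Z_I(\delta)$. Then $|x-y|\leq2a\,d_j(x)$, so $d_j(x)\leq2d_j(y)\leq4\delta s(y)$ and $|x-y|\leq\delta s(y)$. By \eqref{ds} this forces $x\in Z_I(5\delta)$, a contradiction. So the balls miss $X_j$.

\emph{Step 5: property (c).} Outside the sets $Z_I(5\delta)$, (c) follows from the previous stage. Let $x\in X_j\cap Z_I(5\delta)$. At $z(x)$ we have $\nabla G=(\cos\theta,\sin\theta)$, and $\nabla^2G$ has eigenvalues $0$ and $-k$. By \eqref{grad} and \eqref{orth}, $|\Pi\nu|\leq C\delta$. If $\cos\theta\neq0$, then also $0\leq u\leq\delta s$ and $|\nu-\nabla u|\leq C(\delta+\sin\theta)$, so that
\[
|(\nabla^2u)\nu|=|(\nabla^2u)(\nu-\nabla u)|\leq C(\delta+\sin\theta)/s .
\]
Compressing a symmetric endomorphism $\Psi$ to $\nu^\perp$ changes it by at most $3|\Psi\nu|$ in trace norm. We combine this with \eqref{hess}, \eqref{ds}, \eqref{du}, \eqref{curv} and $1/s\leq5\delta/r$. The result is
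\[
|\nabla\Phi|\,S=\cos\theta\,S'+\frac{\sin\theta}r\,\Pi+E,
\]
where
\[
|E|_1\leq C\delta\cos\theta\,|S'|_1+\Big(\frac1{100}+C\delta\Big)\frac{\sin\theta}r+\frac{C\delta}s .
\]
Since $\frac14-\frac{12}{100}>\frac1{10}$ and $\mu_{j+1}-\mu_j=2^{-j-1}$, superadditivity and \eqref{compare} give, for small $\delta$,
\[
|\nabla\Phi|\,p_{\mu_j}(S)\geq\cos\theta\,p_{\mu_{j+1}}(S')+\frac{\sin\theta}{10r}-C\delta\Lambda_{j+1}.
\]
We have $\frac1{10r}\geq2$ and $\cos\theta+\sin\theta\geq1$. Moreover $\Lambda_{l+1}(x')\leq(1+C\delta)\Lambda_{l+1}(x)$ for $l>j$, because $|x-x'|\leq\delta\,d_{j+1}(x)$. Property (c) at $x'$ therefore yields
\[
|\nabla\Phi|\,p_{\mu_j}(S)\geq1+\mu_{j+1}-(1+C\delta)(1-\mu_{j+1})\sum_{l=j+1}^{N-1}e_l\Lambda_{l+1}-C\delta\Lambda_{j+1}.
\]
We divide by $|\nabla\Phi|=1+O(\delta)$ and take $\delta$ small in terms of $j$ and $e_j$. This gives (c).

\emph{Step 6: choice of the $e_j$.} For $j\geq c-1$ put $e_j=2^{-j}\eta$. For $j=c-2,\dots,3$, in this order, put
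\[
e_j=\frac{2^{-j}\eta}{K_{j+1}\cdots K_{c-1}}.
\]
None of these numbers depends on $N$. Let $U=U_3$. By (a), $e_j\Lambda_{j+1}\leq2^{-j}\eta\Lambda$ on $X$ for every $j$. As $\mu_3=0$, (c) gives $p(S)\geq1-\eta\Lambda$. By (b) and (a),
\[
\|S\|\leq\frac1{a\,d_3}\leq\frac{\Lambda_3}a\leq\frac{K_3\cdots K_{c-1}}a\,\Lambda .
\]
Finally $\Lambda\leq\Lambda_3\leq K_3\cdots K_{N-1}$ on $X$.
\end{proof}

\subsection{Approximate metric on the boundary}\label{app}
Let $W$ and $o$ be as in Theorem \ref{Thm3}. Triangulate $W/\partial W$ as a subcomplex $\mathcal K$ of the standard simplex in $\R^N$, $N\geq4$, with $\partial W$ collapsed to the first vertex. Let $q\colon W\to\mathcal K$ be the quotient map. Then $o$ is pulled back by $q$.

Choose a smooth map $f\colon W\to\R^N$ with $|f_i-q_i|<\frac1{10N}$. By Sard's theorem, after adding a small constant vector we may assume that $0$ is a regular value of every $\pi_If$. Outside $f^{-1}(\Sigma_3)$, consider the functions
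\[
\big(f_i-\max\{f_{(3)},\tfrac1{2N}\}\big)_+ .
\]
At each point at least one and at most three of them are nonzero, and the $i$-th is nonzero only where $q_i>0$. Divided by their sum, they define a map to the $2$-skeleton of $\mathcal K$. This map is linearly homotopic to $q$ in $\mathcal K$, relative to $\partial W$. Hence
\begin{equation}\label{vanish}
o\ \text{ restricts to zero in }\ H^3\big(W\setminus f^{-1}(\Sigma_3),\partial W;H\big).
\end{equation}

Let $I(w)$ be the set of indices at which $\max_if_i(w)$ is attained. There is a metric $g$ on $W$ such that, for every $w$, the map $\pi_{I(w)}f$ is a Riemannian submersion near $w$. Indeed, this condition can be met locally, it passes from an index set to its subsets, and it is convex in the dual metric. Since $I(w')\subset I(w)$ for $w'$ near $w$, we can patch dual metrics by a partition of unity.

Now cover $W$ by finitely many open sets $O$, each with an index set $I$, such that near $\overline O$
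\begin{equation}\label{chart}
\pi_If\text{ is a Riemannian submersion, and } f_i>f_l\text{ for }i\in I,\ l\notin I .
\end{equation}
For large $T$ we define
\[
V=(Tf)^{-1}(U),\qquad Y=(Tf)^{-1}(X),
\]
and we give $W$ the metric $T^2g$. Functions on $\R^N$ are pulled back by $Tf$. The symbol $o(1)$ refers to $T\to\infty$ with all other data fixed, while $C$ still denotes absolute constants. In particular, $C$ does not depend on $n$.

By Proposition \ref{p1}(1), $V$ misses $\partial W$ and contains $f^{-1}(\Sigma_3)$ in its interior. By (2), for large $T$ the set $U$ is invariant under small translations in $E_I^\perp$ near each point of $Tf(O)$. So $V$ is locally the preimage of a smooth domain in $E_I$ under the Riemannian submersion $\pi_ITf$. The Hessian of this submersion is $o(1)$, and so is the curvature of $T^2g$. Thus $Y=\partial V$ is smooth, and for large $T$ its second fundamental form satisfies
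\begin{equation}\label{SY}
\|S\|\leq2C_0\Lambda,\qquad p(S)\geq\tfrac12-\eta\Lambda .
\end{equation}
In view of \eqref{vanish}, it remains to show that $Y$ is positive.

Let $\sigma_\pm=\tr S_\pm$ and $\sigma=\sigma_++\sigma_-$. We have $|S|^2\leq\|S\|\sigma$ and $\|S\|=\frac23(\sigma_+-10\sigma_--p(S))$. Therefore
\[
(\tr S)^2-|S|^2\geq\tfrac13\sigma_+^2+4\sigma_+\sigma_-+\tfrac{23}3\sigma_-^2+\tfrac23\sigma\,p(S)\geq\tfrac13\sigma^2-\tfrac23\eta\Lambda\sigma .
\]
Since $\Lambda\geq1$, the Gauss equation for the induced metric on $Y$ gives, for large $T$,
\begin{equation}\label{RY}
R\geq\tfrac14\sigma^2-2\eta^2\Lambda^2 .
\end{equation}
It also gives $|\ric|\leq2\sigma^{3/2}\|S\|^{1/2}+o(1)\leq\frac1{16}\sigma^2+C\Lambda^2$. Hence
\begin{equation}\label{RicY}
|\ric|\leq\tfrac14R+C\Lambda^2 .
\end{equation}
Finally, $\sigma\geq p(S)$ and \eqref{SY} imply
\begin{equation}\label{one}
1\leq8\sigma^2+8\eta^2\Lambda^2 .
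\end{equation}

\subsection{Positivity of the Paneitz operator}\label{pan}
We have no bound for $\Lambda$ which is independent of $n$. However, $\Lambda$ is large only near strata of high codimension, and there a Hardy inequality controls it. For Lipschitz functions on $Y$, put
\[
\mathcal E(\varphi)=\int_Y|\nabla\varphi|^2+(\sigma^2+1)\varphi^2 .
\]
Let $\mathcal M$ be the set of integers $c,2c,4c,\dots$ which are less than $N$. For $m\in\mathcal M$ define, outside $\Sigma_m$,
\[
v=\big((x_i-x_{(m)})_+\big)_{i=1}^N,\qquad\rho=|v|,\qquad\lambda_m=m/\rho .
\]
Then $d_m\leq\rho\leq\sqrt m\,d_m$. Grouping the terms of $\Lambda^4$ in dyadic blocks, we get
\begin{equation}\label{dyadic}
\Lambda^4\leq1+\sum_{m\in\mathcal M}\frac{\lambda_m^4}m,\qquad\Lambda^2\leq1+\sum_{m\in\mathcal M}\frac{\lambda_m^2}{\sqrt m},\qquad\sum_{m\in\mathcal M}\frac1{\sqrt m}\leq1 .
\end{equation}
The next lemma comes from the first variation formula, as does Carron's Hardy inequality on submanifolds \cite{Cn}.

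\begin{lemma}\label{hardy}
For large $T$, $\int_Y\lambda_m^2\varphi^2\leq20\,\mathcal E(\varphi)$ for all $m\in\mathcal M$. Consequently $\int_Y\Lambda^2\varphi^2\leq21\,\mathcal E(\varphi)$.
\end{lemma}
\begin{proof}
The field $v$ is continuous and piecewise linear. On each linear piece, $\tr\nabla v=m$, $\nabla_vv=v$ and $\|\nabla v\|\leq1+\sqrt m$. So $\Xi=v/\rho^2$ satisfies
\[
|\Xi|=\rho^{-1},\qquad\operatorname{div}\Xi=(m-2)\rho^{-2},\qquad\|\nabla\Xi\|\leq3(1+\sqrt m)\rho^{-2}.
\]
Consider a set $O$ as in \eqref{chart}. If $|I|>m$, then $\Xi$ involves only the coordinates in $I$ and is invariant under their simultaneous translation. So $\pi_I\Xi$ is a field on $E_I$ with the same divergence, and we take its horizontal lift. If $|I|\leq m$, then $\rho^{-1}=o(1)$ on $O$, and we take the zero field.

Patch these fields by a partition of unity independent of $T$. Its gradients are $o(1)$, and $\rho^{-1}\leq\Lambda$ is bounded on $Y$. Since $m-2-3(1+\sqrt m)\geq m/2$, we obtain a Lipschitz field $\widetilde\Xi$ along $Y$ with
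\[
|\widetilde\Xi|\leq\rho^{-1},\qquad\operatorname{div}_Y\widetilde\Xi\geq\frac m{2\rho^2}-o(1).
\]
The identity $\int_Y\operatorname{div}_Y(\varphi^2\widetilde\Xi)=\int_Y(\tr S)\,\varphi^2\langle\widetilde\Xi,\nu\rangle$ now gives
\begin{align*}
\frac m2\int_Y\frac{\varphi^2}{\rho^2}-o(1)\int_Y\varphi^2&\leq\int_Y\big(2|\nabla\varphi|+\sigma|\varphi|\big)\frac{|\varphi|}\rho\\
&\leq\frac m4\int_Y\frac{\varphi^2}{\rho^2}+\frac5m\int_Y\big(|\nabla\varphi|^2+\sigma^2\varphi^2\big).
\end{align*}
This is the first claim. The second follows from \eqref{dyadic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $n\geq16$. For $b\in[\frac15,\frac14]$, \eqref{RY} and \eqref{one} give $bR\geq\frac1{180}(\sigma^2+1)-\eta^2\Lambda^2$. By Lemma \ref{hardy},
\begin{equation}\label{coercive}
\int_Y|\nabla\varphi|^2+bR\varphi^2\geq\Big(\frac1{180}-21\eta^2\Big)\mathcal E(\varphi)\geq\frac1{200}\,\mathcal E(\varphi).
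\end{equation}
Taking $b=\frac{n-2}{4(n-1)}$ shows that the conformal Laplacian of $Y$ is positive. The value $b=\frac{n-4}{4(n-1)}$ corresponds to $D$.

Let $\lambda$ be $1$ or one of the $\lambda_m$. On a set $O$ with $|I|>m$ we have $|\nabla\rho|\leq1+\sqrt m$, and on the others $|\nabla\rho|/\rho=o(1)$. Hence $|\nabla\lambda_m|\leq(2\lambda_m/\sqrt m+o(1))\lambda_m$. Lemma \ref{hardy}, applied to $\lambda\varphi$, gives
\[
\int_Y|\nabla\lambda|^2\varphi^2\leq\frac{101}c\,\mathcal E(\lambda\varphi)\leq\frac1{400}\,\mathcal E(\lambda\varphi),\qquad\int_Y\lambda^4\varphi^2\leq20\,\mathcal E(\lambda\varphi).
\]
We now use the weighted identity familiar from Agmon's estimates \cite{Ag},
\[
\int_Y\lambda^2\varphi\,D\varphi=\int_Y|\nabla(\lambda\varphi)|^2+\frac{n-4}{4(n-1)}R\,(\lambda\varphi)^2-|\nabla\lambda|^2\varphi^2 .
\]
By \eqref{coercive}, the right side is at least $\frac1{400}\mathcal E(\lambda\varphi)$. The left side is at most $(20\,\mathcal E(\lambda\varphi))^{1/2}\|D\varphi\|_{L^2}$. So $\mathcal E(\lambda\varphi)\leq C\|D\varphi\|^2_{L^2}$, and therefore
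\[
\int_Y\lambda^2|\nabla\varphi|^2+\lambda^4\varphi^2\leq C\int_Y(D\varphi)^2 .
\]
By \eqref{dyadic}, the same inequality holds with $\Lambda$ in place of $\lambda$.

On the other hand, \eqref{RicY} implies $R\geq-C\Lambda^2$, and
\[
\frac{nR}{n-1}g-4\ric\geq-C\Lambda^2g,\qquad\frac{nR^2}{4(n-1)}-|\ric|^2\geq-C\Lambda^4 .
\]
Substituting in \eqref{square}, we conclude that
\[
\int_Y\varphi P\varphi\geq\int_Y(D\varphi)^2-\frac Cn\int_Y\big(\Lambda^2|\nabla\varphi|^2+\Lambda^4\varphi^2\big)\geq\Big(1-\frac{C_2}n\Big)\int_Y(D\varphi)^2
\]
with an absolute constant $C_2$. Take $n_0>\max\{16,C_2\}$. As $D$ is injective by \eqref{coercive}, $P$ is positive definite for $n\geq n_0$. By (A2), applied to each component, $Y$ is positive.
\end{proof}

\section{Proof of the main theorem}\label{main}
The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) is the theorem of Lichnerowicz and Hitchin \cite{Hi}. We assume (iii) and show that $M$ is positive, which gives (i) by (A1). We follow the bordism strategy of \cite{GL,St92}, with Kreck's normal $2$-type \cite{Kr} in place of the orientation or spin structure.

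\subsection{Bordism}
Let $H=H_2(M;\Z)=\pi_2(M)$, and regard $w_2(M)$ as a homomorphism $w\colon H\to\Z/2$. Let $B$ be the homotopy pullback of
\[
BSO\xrightarrow{\ w_2\ }K(\Z/2,2)\xleftarrow{\ w\ }K(H,2).
\]
Then $\pi_1(B)=\pi_3(B)=0$, and $M$ has a $B$-structure which induces an isomorphism on $\pi_2$. The classes of positive manifolds form a subgroup of the $B$-bordism group.

\begin{lemma}\label{bord}
If $n\geq7$ and $M$ is $B$-bordant to a positive manifold $M'$, then $M$ is positive.
\end{lemma}
\begin{proof}
Let $W$ be the bordism. Since $\dim W\geq8$, surgery in its interior makes $W\to B$ $4$-connected \cite[Proposition 4]{Kr}. Then $(W,M)$ is $3$-connected. As $3\leq\dim W-4$, the manifold $W$ is built from $M$ without handles of index at most $3$ \cite[Theorem 3]{Wa71}. Reading the handles backwards, we obtain $M$ from $M'$ by adding spheres and doing surgeries of codimension at least four. Theorem \ref{Thm2} applies.
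\end{proof}

We need the following facts. All bundles in them have structure groups acting by isometries.
\begin{itemize}
\item[(B1)] The kernel of $\alpha\colon\Omega^\spin_*\to ko_*$ is represented by $\HP^2$-bundles \cite{St92,KS}. For any space $X$, the map $\Omega_*^\spin(X)\to ko_*(X)$ is onto after localizing at $2$, and its kernel is then generated by $\HP^2$-bundles over manifolds mapping to $X$ \cite{St94}.
\item[(B2)] Every class in $\Omega^{SO}_n$, $n>0$, is represented by a $\CP^2$-bundle \cite{Fu}.
\item[(B3)] An unoriented bordism class contains a spin$^c$ manifold if its Stiefel--Whitney numbers involving $w_1$ or $w_3$ vanish. The kernel of the map from $\Omega_*^{SO}$ to unoriented bordism is $2\Omega_*^{SO}$. The torsion of $\Omega_*^{SO}$ has order two, and $\Omega^U_*$ maps onto $\Omega_*^{SO}$ modulo torsion. For $d=0,\dots,6$, the groups $\Omega_d^{\spinc}$ are $\Z,0,\Z,0,\Z^2,0,\Z^2$. See \cite{Sg}.
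\end{itemize}

Write $BT^k=(\CP^\infty)^k$. Since $\CP^\infty$ is the Thom space of the universal line bundle, there is an exact sequence
\begin{equation}\label{exact}
0\to\Omega_n^\spin(BT^{k-1})\to\Omega_n^\spin(BT^k)\xrightarrow{\ \Theta\ }\Omega_{n-2}^{\spinc}(BT^{k-1})\to0 .
\end{equation}
Here $\Theta$ takes the zero set of a generic section of the last line bundle $L$, which becomes the determinant bundle of the spin$^c$ structure.

Let $h$ denote the hyperplane class, or on a product the sum of these classes. Let $\mathcal Q\subset\CP^5$ be the smooth quadric. The spin$^c$ Dirac operator of $\Theta((\CP^1)^i,h)$ has index $1$. The class $\Theta(\CP^3,h)$ has index $0$ and signature $1$. The class $\Theta(\mathcal Q,h)$ has index $0$ and $c_1(L)^3=2$, and this number is even on every spin$^c$ $6$-manifold. By (B3), it follows that
\begin{equation}\label{low}
\text{these classes generate }\Omega_d^{\spinc}\text{ for }d\leq6 .
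\end{equation}
In the same way, $\Omega_4^{\spinc}$ is generated by $\CP^2$ with $c_1(L)=h$ and with $c_1(L)=3h$.

The next lemma is a consequence of (B1). For sharper results of this kind, see Granath \cite{Gr} and the work of Botvinnik and Rosenberg discussed there.

\begin{lemma}\label{spinc}
The group $\Omega_*^{\spinc}$ is generated by $\HP^2$-bundles and by products of complex projective spaces, with suitable spin$^c$ structures.
\end{lemma}
\begin{proof}
We identify $\Omega_d^{\spinc}$ with $\widetilde\Omega_{d+2}^\spin(\CP^\infty)$ by \eqref{exact}. First invert $2$. The Atiyah--Hirzebruch spectral sequence collapses. So the spaces $\CP^a$, with $c_1(L)=h$ or $2h$, generate $\Omega_*^{\spinc}$ as a module over $\Omega_*^\spin$. By (B1), the latter ring is generated modulo $\HP^2$-bundles by the K3 surface. This surface is spin$^c$ bordant to a sum of copies of $\pm\CP^2$.

Now localize at $2$. The map $\Theta$ takes the $\HP^2$-bundles in (B1) to $\HP^2$-bundles, so it suffices to find generators of $\widetilde{ko}_{d+2}(\CP^\infty)$. The quotient $\CP^{2l+2}/\CP^{2l}$ is stably the $4l$-fold suspension of $\CP^2$. By Wood's theorem, the index identifies $\widetilde{ko}_{*+2}(\CP^2)$ with $ku_*$. Hence our group vanishes for odd $d$. For even $d$, let $\phi_l$ be the index twisted by $(L-2+L^{-1})^l$. It vanishes on classes from $\CP^{2l}$ and is an isomorphism on the next quotient. So $(\phi_l)_{4l\leq d}$ is an isomorphism onto a sum of copies of $\Z_{(2)}$.

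Consider $\CP^{2i}\times(\CP^1)^j$ with $4i+2j=d$, where $L$ has degree $1$ on the first factor and degree $2$ on the others. The bundle $\mathcal O(2)$ is congruent to $1$ modulo $2$ in $K(\CP^1)$. Thus $\phi_i$ is odd on this manifold, and $\phi_l$ is even for $l>i$. So these manifolds generate.
\end{proof}

\subsection{Torsion-free second homology}
Suppose $H=\Z^k$. If $n=5$, then $M$ is $S^5$ or a connected sum of linear $S^3$-bundles over $S^2$ \cite{Ba}. It is positive by Lemma \ref{bundle} and Theorem \ref{Thm2}. Let $n\geq6$. We first show that $M$ is $B$-bordant to a positive manifold.

If $w\neq0$, a suitable basis of $H$ gives $B\simeq B\spinc\times BT^{k-1}$. The group $\Omega_*^{\spinc}(BT^{k-1})$ is a free $\Omega_*^{\spinc}$-module on the products $\CP^{a_1}\times\dots\times\CP^{a_{k-1}}$, with any fixed spin$^c$ structures. The claim follows from Lemmas \ref{spinc} and \ref{bundle}.

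If $w=0$, then $B\simeq B\spin\times BT^k$. We show by induction on $k$ that every class with $\alpha=0$ has a positive representative. For $k=0$ this is (B1) and Lemma \ref{bundle}. Positive spin manifolds have $\alpha=0$. So by \eqref{exact}, it is enough to show that $\Theta$ maps the positive classes onto $\Omega_{n-2}^{\spinc}(BT^{k-1})$.

For $n\geq9$, a spin$^c$ manifold $\Sigma$ is the image of the $S^2$-bundle $S(L\oplus\R)\to\Sigma$, equipped with the line bundle dual to the section at the north pole. This manifold is spin, and it is positive by Lemma \ref{bundle}. For $n=7$, the target of $\Theta$ is zero.

For $n=6,8$ we use products of copies of $\CP^1$, $\CP^3$ and $\mathcal Q$, which are spin and positive. The target is spanned by the classes $\Sigma\times\prod\CP^{a_i}$, where we give $\CP^1$ and $\CP^3$ their spin structures. These spin factors can be taken out of $\Theta$. It remains to treat $\Sigma$ alone with $\dim\Sigma\leq6$, which is \eqref{low}, and $\Sigma\times\CP^2$ with $\dim\Sigma\leq2$. Map $\CP^3$ to the relevant factor of $BT^{k-1}$ by its hyperplane class $y$. Then $\Theta(\CP^3,h)=\CP^2$. In $\Theta(\CP^3\times\CP^1,h)$, the coefficient of $\CP^2$ is a surface with
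\[
c_1(L)=\langle h^2y^2,[\CP^3\times\CP^1]\rangle=2,
\]
which generates $\Omega_2^{\spinc}$. The other terms have no factor $\CP^2$. This proves the claim.

For $n\geq7$, Lemma \ref{bord} shows that $M$ is positive. Let $n=6$. The argument above shows that $M$ is $B$-bordant to a connected sum $M'$ of products of complex projective spaces. Add as summands linear $S^4$-bundles over $S^2$, which bound disc bundles, so that $H_2(M')\to H$ is onto. Then $M'$ is positive and simply connected, with free homology and $b_3=0$. The kernel of $H_2(M')\to H$ is a direct summand on which $w_2$ vanishes. Surgery on $2$-spheres representing a basis of it has codimension four. It gives a positive simply connected manifold $M''$ with $H_2(M'')=H$ and $b_3=0$, which is $B$-bordant to $M$.

By bordism invariance, $M''$ and $M$ have the same cubic form and the same class $p_1$, and they have the same $w_2$. Wall \cite{Wa66} and Jupp \cite{Ju} showed that these invariants and $b_3$ classify closed smooth simply connected $6$-manifolds with free homology. So $M$ is the connected sum of $M''$ with copies of $S^3\times S^3$, and it is positive.

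\subsection{Proof of Theorem \ref{Thm1} in large dimensions}
Let $n\geq n_0$, with $H$ arbitrary. Put $B_1=B\spin$ if $w=0$, and $B_1=BSO$ otherwise. We claim that $M$ is $B_1$-bordant to a positive manifold $M'$ whose $B_1$-structure lifts to $B$.

If $w=0$, take the $\HP^2$-bundle given by (B1), with the constant map to $K(H,2)$. If $w$ is nonzero on an element of order two, then $w$ has a section. So does $B\to BSO$, and we take the $\CP^2$-bundle given by (B2).

In the remaining case, a decomposition of $H$ into cyclic groups shows that $w$ factors through $\Z/4$. Then $w_3(M)=Sq^1w_2(M)=0$. By (B3), the oriented class of $M$ differs from that of a spin$^c$ manifold by an element of $2\Omega_n^{SO}$, and such elements come from $\Omega_n^U$. By Lemmas \ref{spinc} and \ref{bundle}, $M$ is oriented bordant to a positive spin$^c$ manifold $M'$. A homomorphism $\Z\to H$ whose composition with $w$ is onto gives $M'$ a $B$-structure. This proves the claim.

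Let $W$ be a $B_1$-bordism from $M$ to $M'$. The fiber of $B\to B_1$ is $K(\ker w,2)$, and $B_1$ is simply connected. So the only obstruction to extending the $B$-structure from $\partial W$ is a class
\[
o\in H^3(W,\partial W;\ker w).
\]
Let $V$ be the domain given by Theorem \ref{Thm3}. By naturality of the obstruction, the $B$-structure extends over $W\setminus\Int V$. Thus $M$ is $B$-bordant to the positive manifold $M'\sqcup\partial V$. By Lemma \ref{bord}, $M$ is positive. This completes the proof of Theorem \ref{Thm1}. \qed

\begin{proof}[Proof of Corollary \ref{Cor1}]
The first statement is the case $H_2=0$ of Theorem \ref{Thm1}. For the second, take a connected sum of copies of $S^1\times S^{n-1}$, one for each generator. Do surgery on disjoint circles representing the relations. These have trivial normal bundles and codimension $n-1\geq4$. Now apply Lemma \ref{bundle}, Theorem \ref{Thm2} and (A1).
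\end{proof}

\noindent\textbf{Remark 3.}
The Paneitz operator of a positive metric has a positive Green's function \cite{GM}. So for $n\geq6$, every positive manifold obtained here can serve as the summand $N$ in Lin's gluing theorem \cite[Theorem 1]{Lin}.

\begin{thebibliography}{Wa71}
\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.
\bibitem[ADH]{ADH} B. Ammann, M. Dahl and E. Humbert, \emph{Smooth Yamabe invariant and surgery}, J. Differential Geom. 94 (2013).
\bibitem[Ba]{Ba} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. 82 (1965).
\bibitem[BL]{BL} B. Botvinnik and M. Labbi, \emph{Compact manifolds with positive $\Gamma_2$-curvature}, arXiv:1305.5313.
\bibitem[Br]{Br} T. Branson, \emph{Differential operators canonically associated to a conformal structure}, Math. Scand. 57 (1985).
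\bibitem[Ca]{Ca} R. Carr, \emph{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc. 307 (1988).
\bibitem[Cn]{Cn} G. Carron, \emph{In\'egalit\'es de Hardy sur les vari\'et\'es riemanniennes non-compactes}, J. Math. Pures Appl. 76 (1997).
\bibitem[Fu]{Fu} S. F\"uhring, \emph{Bordism and projective space bundles}, arXiv:2006.15394.
\bibitem[Gr]{Gr} E. Granath, \emph{Scalar curvature and transfer maps in Spin and Spin$^c$ bordism}, arXiv:2509.02793.
\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem[GHL]{GHL} M. Gursky, F. Hang and Y.-J. Lin, \emph{Riemannian manifolds with positive Yamabe invariant and Paneitz operator}, Int. Math. Res. Not. (2016).
\bibitem[GM]{GM} M. Gursky and A. Malchiodi, \emph{A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature}, J. Eur. Math. Soc. 17 (2015).
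\bibitem[HY]{HY} F. Hang and P. Yang, \emph{$Q$-curvature on a class of manifolds with dimension at least 5}, Comm. Pure Appl. Math. 69 (2016).
\bibitem[Hi]{Hi} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).
\bibitem[Ho]{Ho} S. Hoelzel, \emph{Surgery stable curvature conditions}, Math. Ann. 365 (2016).
\bibitem[Ju]{Ju} P. Jupp, \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973).
\bibitem[Kr]{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[KS]{KS} M. Kreck and S. Stolz, \emph{$\HP^2$-bundles and elliptic homology}, Acta Math. 171 (1993).
\bibitem[LP]{LP} J. Lee and T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).
\bibitem[Li]{Li} M. Li, \emph{On the positivity of Yamabe invariant and Paneitz operator}, arXiv:2608.09279.
\bibitem[Lin]{Lin} Y.-J. Lin, \emph{Connected sum construction of constant $Q$-curvature manifolds in higher dimensions}, Differential Geom. Appl. 40 (2015).
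\bibitem[Pa]{Pa} S. Paneitz, \emph{A quartic conformally covariant differential operator for arbitrary pseudo-Riemannian manifolds (summary)}, SIGMA 4 (2008).
\bibitem[QR]{QR} J. Qing and D. Raske, \emph{On positive solutions to semilinear conformally invariant equations on locally conformally flat manifolds}, Int. Math. Res. Not. (2006).
\bibitem[Ra]{Ra} D. Raske, \emph{Connected sums of closed Riemannian manifolds and fourth order conformal invariants}, arXiv:0806.3800.
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem[Sh]{Sh} J.-P. Sha, \emph{Handlebodies and $p$-convexity}, J. Differential Geom. 25 (1987).
\bibitem[St92]{St92} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992).
\bibitem[St94]{St94} S. Stolz, \emph{Splitting certain MSpin-module spectra}, Topology 33 (1994).
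\bibitem[Sg]{Sg} R. Stong, \emph{Notes on cobordism theory}, Princeton Univ. Press, 1968.
\bibitem[Wa66]{Wa66} C. T. C. Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. 1 (1966).
\bibitem[Wa71]{Wa71} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. 3 (1971).
\end{thebibliography}

\end{document}
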